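\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,bm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Hm}{\mathcal{H}}
\newcommand{\Per}{\mathcal{P}}
\newcommand{\hh}{\bm{h}}
\newcommand{\nn}{\bm{n}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title[Minkowski inequalities for integral varifolds]{Sharp Minkowski inequalities for integral varifolds with integrable mean curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

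\begin{document}

\begin{abstract}
We prove that the round sphere is the unique minimizer of the total absolute mean curvature among all integral $2$-varifolds in $\R^3$ with given mass and integrable mean curvature. In every dimension we obtain, for varifolds of codimension one, the sharp lower bound in terms of the least enclosing perimeter. In particular, balls are the unique minimizers at given volume among sets of finite perimeter with integrable distributional mean curvature. No regularity, orientability or compactness of the support is assumed. The main tool is a comparison, with constant one, between the first variation of a varifold and the mean curvature of the least perimeter envelopes of its thickenings.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
For a hypersurface of $\R^{n+1}$ we denote by $H$ the sum of the principal curvatures, so that $H=n$ on the unit sphere $\Sph^n$. The following result goes back to 1903.

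\medskip
\noindent{\bf Minkowski inequality.} {\it If $\Sigma\subseteq\R^3$ is a smooth closed convex surface, then
\begin{equation}\label{classical}
\Big(\int_\Sigma |H|\,d\Hm^2\Big)^2\geq 16\pi\,\Hm^2(\Sigma),
\end{equation}
and equality holds only for round spheres.}
\medskip

Guan and Li \cite{GL} proved \eqref{classical} and its higher-dimensional analogue for star-shaped mean convex domains, and Huisken did so for outward minimizing domains; see \cite[Theorem 6]{GL}. For arbitrary smooth domains, Agostiniani, Fogagnolo and Mazzieri \cite{AFM} obtained the inequality with the area replaced by the area of the outward minimizing hull. Very recently Li and Li \cite{LL}, Fogagnolo and Mazzieri \cite{FM}, and Luo and Wei \cite{LW} independently proved \eqref{classical} for all closed embedded surfaces in $\R^3$, which answers a question from \cite{DHMT}. The weakest regularity treated in these papers is $C^{1,1}$, in \cite{LW}.

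Both sides of \eqref{classical} are defined for integral varifolds, the standard class of singular surfaces possessing a mean curvature. This leads to the following problem.
\begin{equation*}\tag{$M$}
\begin{split}
&\mbox{\it Does the Minkowski inequality hold, with the same constant and the same}\\
&\mbox{\it extremals, for every integral varifold with integrable mean curvature?}
\end{split}
\end{equation*}
The corresponding problem for Brendle's isoperimetric inequality \cite{Br} was solved by Santilli \cite{Sa} and Tsiamis \cite{Ts}; see also Gaudet \cite{Ga}. Their results give \eqref{classical} for integral varifolds with $4\pi$ in place of $16\pi$. To our knowledge this is the best bound available so far.

There is an essential difference between the two problems. Brendle's inequality holds for the total variation of an arbitrary first variation, singular part included. The Minkowski inequality is false in that generality, even for boundaries of convex bodies; see Remark \ref{rmk lens}. Thus a solution of $(M)$ has to use the absolute continuity of the first variation, a property that is neither quantitative nor closed under varifold convergence. Moreover, $(M)$ cannot be reduced to the smooth case by approximation. By a theorem of White \cite{Wh}, a varifold with a triple junction, such as a double bubble, is not a limit of closed surfaces with bounded total absolute mean curvature.

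\subsection{The main theorems}
Throughout the paper $n\geq2$.

\begin{definition}[Integrable mean curvature]\label{def integrable}
An integral $n$-varifold $V$ in $\R^{n+1}$ has \emph{integrable mean curvature} if $0<\|V\|(\R^{n+1})<\infty$ and there is $\hh\in L^1(\|V\|,\R^{n+1})$ such that
\begin{equation}\label{first variation}
\delta V(X)=\int \hh\cdot X\,d\|V\|\qquad\textrm{for all }X\in C^1_c(\R^{n+1},\R^{n+1}).
\end{equation}
\end{definition}

Our first result answers $(M)$ in the affirmative.

\begin{theorem}\label{main}
If $V$ is an integral $2$-varifold in $\R^3$ with integrable mean curvature, then
\begin{equation}\label{main inequality}
\Big(\int|\hh|\,d\|V\|\Big)^2\geq16\pi\,\|V\|(\R^3).
\end{equation}
Equality holds if and only if $V$ is a round sphere with multiplicity one.
\end{theorem}

We write $\Per$ for the perimeter, $|\cdot|$ for the Lebesgue measure and $\omega_k$ for the volume of the unit ball of $\R^k$.

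\begin{definition}[Least enclosing perimeter]
For a measurable set $\Omega\subseteq\R^{n+1}$ we put
$$\Per^*(\Omega)=\inf\{\Per(F):\Omega\subseteq F,\ |F|<\infty\}.$$
We call $\Omega$ \emph{outward minimizing} if $\Per^*(\Omega)=\Per(\Omega)$.
\end{definition}

Our second result extends the inequality of \cite{AFM} to varifolds, in all dimensions.

\begin{theorem}\label{main n}
Let $V$ be an integral $n$-varifold in $\R^{n+1}$ with integrable mean curvature, and let $\Omega$ be a set of finite perimeter and finite volume such that $\Hm^n\llcorner\partial^*\Omega\leq\|V\|$. Then
\begin{equation}\label{main n inequality}
\int|\hh|\,d\|V\|\geq n\,\Hm^n(\Sph^n)^{\frac1n}\,\Per^*(\Omega)^{\frac{n-1}n}.
\end{equation}
\end{theorem}

\begin{corollary}\label{volume}
Let $\Omega\subseteq\R^{n+1}$ be a set of finite perimeter with $0<|\Omega|<\infty$, and suppose that the multiplicity one varifold of $\partial^*\Omega$ has integrable mean curvature. Then
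$$\int_{\partial^*\Omega}|\hh|\,d\Hm^n\geq n\,\Hm^n(\Sph^n)\Big(\frac{|\Omega|}{\omega_{n+1}}\Big)^{\frac{n-1}{n+1}},$$
with equality if and only if $\Omega$ is a ball up to a null set. If $\Omega$ is outward minimizing, then \eqref{main n inequality} holds with $\Per(\Omega)$ in place of $\Per^*(\Omega)$.
\end{corollary}

\begin{remark}\label{rmk lens}
Both theorems fail if a singular part is allowed in $\delta V$ and $\int|\hh|\,d\|V\|$ is replaced by $\|\delta V\|(\R^{n+1})$. Consider the convex lens bounded by two congruent spherical caps that span a unit $(n-1)$-sphere. As the lens flattens, its perimeter tends to $2\omega_n$ and the total first variation of its boundary tends to $2n\omega_n$. Since $\Hm^n(\Sph^n)>2\omega_n$, thin lenses violate \eqref{main inequality} and \eqref{main n inequality}.
\end{remark}

\begin{remark}
The varifolds in Definition \ref{def integrable} can be very irregular. For instance, a sum of spheres with dense centres and radii $t_i$, where $\sum_i t_i^{n-1}<\infty$, has integrable mean curvature and is supported on all of $\R^{n+1}$.
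\end{remark}

\begin{remark}
For $n\geq3$ we do not prove \eqref{main n inequality} with the whole mass of $V$ in place of $\Per^*(\Omega)$. That statement is open even for smooth mean convex domains; see \cite[Section 1]{FM}.
\end{remark}

\subsection{Method of proof and organization of the paper}
The proofs of \eqref{classical} in \cite{FM} and \cite{LW} enclose the surface in a hull whose boundary is minimal away from the contact set. They combine Topping's mean width estimate \cite{To26} for the hull with the first variation of area under dilations, and we use this scheme in the last step of the proof of Theorem \ref{main}. It rests on the fact that the mean curvature measure of the hull is a part of the mean curvature measure of the surface. For $C^{1,1}$ surfaces this fact is immediate. The hull of a singular set, however, may carry curvature on edges and on other sets of zero area. Our main task is to exclude any such gain of curvature when $\hh\in L^1$.

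We cover almost all of the varifold by finitely many balls of a small radius $r$, centred at points where the area ratios are nearly at least one. The least perimeter envelope of these balls is studied in section \ref{section envelopes}. Its mean curvature is carried by spherical pieces, and we record it as a measure on $\R^{n+1}\times\Sph^n$, that is, together with the normal direction. In section \ref{section comparison} we prove that, as $r\to0$, every limit of these measures lies on the graph of $\hh/|\hh|$ and is bounded by $|\hh|\,\|V\|$. This is Theorem \ref{comparison}, a varifold counterpart of the Lewy--Stampacchia inequality for the obstacle problem \cite{LS}.

To prove it we test the first variation with the gradient of a convex function of the distance to the boundary of the envelope. Fields of this kind are familiar from maximum principles for varifolds, see \cite{SW}. Here the field is translated in a fixed direction by slightly less than $r$, and then mollified at a much smaller scale. The translation isolates one normal direction. The mollification lets the mass of the varifold detect the curvature of the envelope, asymptotically without loss. Theorems \ref{main} and \ref{main n} are deduced in sections \ref{section main} and \ref{section main n}.

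\section{Preliminaries}\label{section preliminaries}

The open ball with centre $x$ and radius $t$ is $B_t(x)$.

\subsection{Varifolds}
Our references are \cite{Al} and \cite{Si}. Given $V$ as in Definition \ref{def integrable}, we write
$$\mu=\|V\|=\theta\,\Hm^n\llcorner S,\qquad \sigma=|\hh|\,\mu,$$
where $S$ is a countably rectifiable Borel set and $\theta\geq1$ on $S$. We denote by $T_x$ the orthogonal projection onto the approximate tangent plane at $x$. Thus $\delta V(X)=\int\Div_SX\,d\mu$ with $\Div_SX(x)=\tr(T_x\,DX(x))$. We fix a Borel map $\nn:\R^{n+1}\to\Sph^n$ such that $\hh=|\hh|\,\nn$ holds $\mu$-a.e. The density $\Theta^n(\mu,x)$ exists and is at least $1$ at $\mu$-a.e.\ $x$. We use the following four results.

\begin{enumerate}
\item[(V1)] (\cite[5.8]{Bk}) $T_x\hh(x)=0$ for $\mu$-a.e.\ $x$.
\item[(V2)] (\cite[5.1]{Al}) If $\Theta^n(\mu,x)\geq1$ and $\sigma(B_t(x))\leq\lambda\,\mu(B_t(x))$ for all $t>0$, then $\mu(B_t(x))\geq\exp(-\lambda t)\,\omega_nt^n$ for all $t>0$.
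\item[(V3)] (\cite[7.1]{Al}, applied to the restriction of $V$ to a ball) If $n=2$, there is an absolute constant $\gamma$ such that, for every $x$ and a.e.\ $t>0$,
$$\mu(B_t(x))^{1/2}\leq\gamma\Big(\frac{d}{dt}\mu(B_t(x))+\sigma(B_t(x))\Big).$$
\item[(V4)] (\cite[6.12]{Me}) Say that a Borel set $Y$ \emph{splits} $V$ if both $Y$ and its complement have positive $\mu$ measure and
$$\int_Y\Div_SX\,d\mu=\int_Y\hh\cdot X\,d\mu\qquad\textrm{for all }X\in C^1_c(\R^{n+1},\R^{n+1}).$$
Call $V$ \emph{indecomposable} if no set splits it. Then $V$ is a finite or countable sum of indecomposable varifolds $V_i$. They are restrictions of $V$ to disjoint Borel sets, and each of them satisfies \eqref{first variation} with the same $\hh$.
\end{enumerate}

\subsection{Almost minimizers of the perimeter}\label{subsection regularity}
Suppose that $E\subseteq\R^{n+1}$ is bounded, $\Lambda<\infty$, and $\Per(E)\leq\Per(F)+\Lambda|E\triangle F|$ for all $F$ of finite volume. Then the set of density points of $E$ is open, and we identify $E$ with it. There is a compact set $Z\subseteq\partial E$ such that $E$ is a $C^1$ domain near each point of $\partial E\setminus Z$. The set $Z$ is empty if $n\leq6$, and has Hausdorff dimension at most $n-7$ otherwise. A boundary point at which some blow-up is a half-space does not belong to $Z$. See \cite[Part III]{Ma}.

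A minimizing cone that contains a half-space is a half-space \cite[36.5]{Si}. Hence no point of $Z$ lies on the boundary of a ball contained in $E$.

\subsection{Inequalities for convex sets and regular hypersurfaces}
For a nonempty compact convex set $K\subseteq\R^3$ we define
$$W(K)=\int_{\Sph^2}\Big(\max_{x\in K}x\cdot u-\min_{x\in K}x\cdot u\Big)\,d\Hm^2(u),\qquad A(K)=\lim_{t\to0^+}\Per(K+B_t(0)),$$
and we let $R(K)$ be its circumradius. The inequalities of Minkowski \cite[Chapter 7]{Sc} and Linhart \cite{Li} read
\begin{equation}\label{convex inequalities}
W(K)^2\geq16\pi A(K),\qquad W(K)\geq4\pi R(K).
\end{equation}
The first one is strict unless $K$ is a ball or a point.

\begin{theorem}[{Topping \cite[Theorem 1.4 and Remark 1.5]{To26}}]\label{Topping}
If $\Sigma\subseteq\R^3$ is a closed connected embedded surface of class $C^{1,1}$, then
$$\int_\Sigma|H|\,d\Hm^2\geq W(\conv\Sigma).$$
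\end{theorem}

\begin{theorem}[{\cite[Theorem 1.1]{AFM}}]\label{AFM}
If $F\subseteq\R^{n+1}$ is a bounded open set with smooth boundary, then
$$\int_{\partial F}|H|\,d\Hm^n\geq n\,\Hm^n(\Sph^n)^{\frac1n}\,\Per^*(F)^{\frac{n-1}n}.$$
\end{theorem}

\section{Envelopes of finite unions of balls}\label{section envelopes}

In this section we fix $r>0$ and a nonempty finite set $N\subseteq\R^{n+1}$, and we put $O=\bigcup_{a\in N}B_r(a)$. Intersecting a set of finite volume with a convex set does not increase its perimeter. Therefore, by compactness, the infimum $\Per^*(O)$ is attained by a bounded set $E\supseteq O$. We call such a set an \emph{envelope} of $(N,r)$.

\begin{lemma}\label{lem envelope}
An envelope $E$ satisfies
\begin{equation}\label{almost minimal}
\Per(E)\leq\Per(F)+\frac{n+1}r\,|O\setminus F|\qquad\textrm{whenever }|F|<\infty.
\end{equation}
Take $E$ open and let $Z$ be its singular set, as in \ref{subsection regularity}. Then $Z\cap\overline O=\varnothing$, the hypersurface $\partial E\setminus Z$ is locally $C^{1,1}$, and it is smooth and minimal outside $\overline O$. For each $z\in\partial E\cap\overline O$ there is exactly one $a\in N$ with $|z-a|\leq r$, and the exterior normal is $\nu_E(z)=(z-a)/r$. Finally, $H=n/r$ at $\Hm^n$-a.e.\ point of $\partial E\cap\overline O$.
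\end{lemma}

\begin{proof}
Let $B=B_r(a)$. The divergence theorem for the field $(y-a)/r$ gives
$$\Per(F\cap B)\geq\frac{n+1}r\,|F\cap B|=\Per(B)-\frac{n+1}r\,|B\setminus F|.$$
By submodularity, $\Per(F\cup B)\leq\Per(F)+\frac{n+1}r|B\setminus F|$. Adding the balls one at a time and using $\Per(E)\leq\Per(F\cup O)$, we obtain \eqref{almost minimal}. So \ref{subsection regularity} applies, and $Z\cap\overline O=\varnothing$. Outside $\overline O$ the set $E$ is a local perimeter minimizer, so its regular boundary is smooth and minimal there.

If $z\in\partial E$ and $|z-a|\leq r$, then $B_r(a)\subseteq E$ is tangent at $z$ to the $C^1$ hypersurface $\partial E$. Hence $a=z-r\nu_E(z)$, which determines $a$. Near $z$ the obstacle is therefore a single ball, and $C^{1,1}$ regularity is the classical result for smooth obstacles; see \cite{BK} and \cite[Theorem 1.3]{HI}. The last assertion holds because the second derivatives of two $C^{1,1}$ functions agree almost everywhere on their coincidence set.
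\end{proof}

\begin{definition}[Mean curvature measure of an envelope]
For $a\in N$ let $U_a=\{u\in\Sph^n:a+ru\in\partial E\}$. We define a measure on $\R^{n+1}\times\Sph^n$ by
$$m_E=n\,r^{n-1}\sum_{a\in N}\delta_a\otimes(\Hm^n\llcorner U_a).$$
\end{definition}

By Lemma \ref{lem envelope} we have $H\geq0$ almost everywhere on $\partial E$, and
\begin{equation}\label{measure formula}
\int\phi\,dm_E=\int_{\partial E}\phi\big(z-r\nu_E(z),\nu_E(z)\big)\,H(z)\,d\Hm^n(z)
\end{equation}
for every continuous $\phi$. We also introduce
$$d(y)=\dist(y,\R^{n+1}\setminus E),\qquad Q_a=\{a+tu:u\in U_a,\ 0<t<r\},\qquad Q=\bigcup_{a\in N}Q_a.$$
The function $d(y)^2-|y|^2$ is an infimum of affine functions. Hence $d$ is locally semiconcave in $E$ and has a second order expansion at almost every point of $E$. At such points we put
$$\nu=-\nabla d\in\Sph^n,\qquad L=-D^2d.$$

\begin{lemma}\label{lem distance}
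The sets $Q_a$ are pairwise disjoint, and $d(y)=r-|y-a|$ on $Q_a$. Almost everywhere in $E$ we have
\begin{equation}\label{hessian}
L\nu=0,\qquad L\geq-\frac1d\,I,\qquad \tr L\geq\frac nr\,\bm 1_Q.
\end{equation}
\end{lemma}

\begin{proof}
Let $y=a+tu\in Q_a$. Since $B_r(a)\subseteq E$ and $a+ru\in\partial E$, the point $a+ru$ is the unique point of $\partial E$ nearest to $y$. By Lemma \ref{lem envelope} it determines $a$. This proves the first sentence. It follows that $\tr L=n/|y-a|\geq n/r$ almost everywhere on $Q_a$.

Now let $y\in E$ be a point of second order differentiability of $d$, and let $z=y+d(y)\nu(y)$ be its nearest point on $\partial E$. We have $d(y+v)\leq|y+v-z|$ for all $v$, with equality when $y+v$ lies on the segment from $y$ to $z$. Consequently the quadratic form $L+(I-\nu\otimes\nu)/d$ is nonnegative and vanishes at $\nu$. This gives the first two relations in \eqref{hessian}.

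It remains to show that $\tr L\geq0$ almost everywhere. The point $z$ is touched by an interior ball, so $z\notin Z$ and $\nu_E(z)=\nu(y)$. The map $(z,t)\mapsto z-t\nu_E(z)$ is locally Lipschitz on $(\partial E\setminus Z)\times\R$, and so it maps null sets to null sets. Thus, for almost every $y$, the hypersurface $\partial E$ has a pointwise second fundamental form $\mathrm{II}$ at $z$ with $\tr\mathrm{II}\geq0$. For small $v\perp\nu$ there is a point of $\partial E$ of the form $z+v-\big(\frac12\mathrm{II}(v,v)+o(|v|^2)\big)\nu$. Therefore
$$d(y+v)\leq d(y)-\tfrac12\mathrm{II}(v,v)+o(|v|^2).$$
We conclude that $L\geq\mathrm{II}$ on $\nu^\perp$, and so $\tr L\geq0$.
\end{proof}

\section{Comparison of mean curvature measures}\label{section comparison}

Let $V$ be an integral $n$-varifold in $\R^{n+1}$ with integrable mean curvature. We first select the admissible centres and radii.

\begin{lemma}\label{lem good}
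There are bounded Borel sets $G_j\subseteq\spt\mu$ and positive numbers $r_j\to0$ and $\kappa_j\to1$ such that
\begin{equation}\label{bad set}
\frac{\mu(\R^{n+1}\setminus G_j)}{r_j}\to0,\qquad\sigma(\R^{n+1}\setminus G_j)\to0,
\end{equation}
and
\begin{equation}\label{lower density}
\mu(B_t(x))\geq\kappa_j\,\omega_nt^n\qquad\textrm{for }x\in G_j\textrm{ and }0<t\leq r_j.
\end{equation}
\end{lemma}

\begin{proof}
Let $G_j$ be the set of points $x$ such that $\Theta^n(\mu,x)\geq1$ and $\sigma(B_t(x))\leq j\,\mu(B_t(x))$ for all $t>0$. We apply the weak type inequality for the centred maximal function of $\mu$ to $|\hh|\,\bm 1_{\{|\hh|>j/2\}}$. This gives
$$\mu(\R^{n+1}\setminus G_j)\leq\frac{\beta_j}j,\qquad\textrm{where }\beta_j=C(n)\int_{\{|\hh|>j/2\}}|\hh|\,d\mu\to0.$$
Choose $r_j=(\beta_j^{1/2}+j^{-1})/j$. Then the first limit in \eqref{bad set} holds, and the second follows because $\hh\in L^1(\mu)$. Since $jr_j\to0$, (V2) gives \eqref{lower density} with $\kappa_j=\exp(-jr_j)\to1$. Finally, $G_j$ is bounded by \eqref{lower density}, as $\mu$ is finite.
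\end{proof}

We discard finitely many $j$ so that $G_j\neq\varnothing$, and we choose finite sets $N_j'\subseteq G_j$ with
\begin{equation}\label{net}
\dist(x,N_j')\leq r_j^2\qquad\textrm{for all }x\in G_j.
\end{equation}

\begin{theorem}\label{comparison}
Let $N_j''\subseteq\R^{n+1}$ be finite, possibly empty, sets with $r_j^{n-1}\,\#N_j''\to0$. Let $E_j$ be an envelope of $(N_j'\cup N_j'',r_j)$ and put $m_j=m_{E_j}$. Then there are a subsequence and a Borel function $\alpha:\R^{n+1}\to[0,1]$ such that
$$\int\phi\,dm_j\to\int\phi(x,\nn(x))\,\alpha(x)\,d\sigma(x)$$
for every bounded continuous function $\phi$ on $\R^{n+1}\times\Sph^n$.
\end{theorem}

The theorem follows from an estimate for one normal direction at a time. For $e\in\Sph^n$ and $0<\eps\leq\frac1{8n}$ we define
$$D_{\eps,e}=\{u\in\Sph^n:|u-e|<\eps^4\},\qquad f_{\eps,e}(u)=\exp\Big(2\eps-\frac{|u-e|^2}{8\eps}\Big).$$

\begin{lemma}\label{lem directional}
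There are numbers $q_\eps>0$, with $q_\eps\to1$ as $\eps\to0$, such that the measures $m_j$ of Theorem \ref{comparison} satisfy
\begin{equation}\label{directional}
q_\eps\limsup_{j\to\infty}\int_{\R^{n+1}\times D_{\eps,e}}\chi(x)\,dm_j(x,u)\leq\int\chi\,f_{\eps,e}(\nn)\,d\sigma
\end{equation}
for all $e$ and $\eps$ as above and every bounded $C^1$ function $\chi\geq0$ with bounded gradient.
\end{lemma}

\begin{proof}
We keep $\eps$, $e$ and $\chi$ fixed and write $f=f_{\eps,e}$. The symbol $o(1)$ refers to $j\to\infty$, and the constants $C_\eps$ do not depend on $j$. We use the notation of section \ref{section envelopes} for $E_j$, mostly dropping the index $j$. Put
$$\ell=\eps r,\qquad w=\eps^2r,\qquad s=\eps^3r,$$
and let $j$ be so large that $r^2\leq s$.

\smallskip
\emph{Step 1: the test field.} Fix a smooth, radial and radially nonincreasing function $\rho\geq0$ with integral one, which is positive in $B_1(0)$ and zero elsewhere. Let $\rho_s(v)=s^{-n-1}\rho(v/s)$. Define
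$$g=\exp\Big(\frac{\ell-d}w\Big),\qquad\psi=w\,g,\qquad X(x)=\int\rho_s(v)\,\nabla\psi\big(x+(r-\ell)e+v\big)\,dv.$$
The function $\psi$ is Lipschitz and constant outside $E$, and $\nabla\psi=g\,\nu$ almost everywhere in $E$. So $X$ is smooth with compact support, and
\begin{equation}\label{crude}
g\leq C_\eps,\qquad|X|\leq C_\eps,\qquad|DX|\leq C_\eps/r\qquad\textrm{on }\R^{n+1}.
\end{equation}

Let $x\in G_j$, $|v|\leq s$ and $y=x+(r-\ell)e+v$. By \eqref{net} there is $a\in N_j'$ with $|y-a-(r-\ell)e|\leq2s$. Since $B_r(a)\subseteq E$, we get
\begin{equation}\label{depth}
d(y)\geq\ell-2s\geq\ell/2.
\end{equation}
Suppose that $d$ is differentiable at $y$. The point $y+d\,\nu$ lies outside $B_r(a)$, and therefore
$$r-2s\leq|(r-\ell)e+d\,\nu|\leq r-\ell+d-\frac{(r-\ell)\,d}{2(r-\ell+d)}\,|\nu-e|^2.$$
Both $r-\ell$ and $d$ are at least $\ell/2$, so the coefficient of $|\nu-e|^2$ is at least $\ell/8$. Hence $\ell-d\leq2s-\frac\ell8|\nu-e|^2$, that is,
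\begin{equation}\label{g bound}
g(y)\leq f(\nu(y))\leq2.
\end{equation}
In particular $|X|\leq2$ on $G_j$.

\smallskip
\emph{Step 2: the tangential divergence.} The function $\psi$ is locally semiconvex in $E$, being a smooth decreasing function of $d$. Its distributional Hessian in $E$ is thus bounded from below by its absolutely continuous part, which has density
$$g\,\big(L+w^{-1}\nu\otimes\nu\big).$$
Let $x$ and $y$ be as in Step 1, with $T_x$ defined and \eqref{hessian} valid at $y$. Put $\tau=|T_x\nu(y)|$, and let $\xi$ be a unit normal to the tangent plane at $x$. The component of $\xi$ orthogonal to $\nu$ has length $\tau$. By \eqref{hessian}, the eigenvalues of $L$ on $\nu^\perp$ are at most $\tr L+(n-1)/d$. It follows that
\begin{align*}
\tr\big(T_x(L+w^{-1}\nu\otimes\nu)\big)&=\tr L-L(\xi,\xi)+\frac{\tau^2}w\\
&\geq(1-\tau^2)\tr L+\Big(\frac1w-\frac{n-1}d\Big)\tau^2\\
&\geq\frac nr\,\bm 1_Q(y)+\frac{\tau^2}{2w}.
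\end{align*}
In the last line we used \eqref{hessian} together with $\frac{n-1}d\leq\frac1{4w}$ and $\frac nr\leq\frac1{4w}$, which follow from \eqref{depth} and $\eps\leq\frac1{8n}$. With $y=x+(r-\ell)e+v$ we set
$$I_j(x)=\frac nr\int\rho_s(v)\,g(y)\,\bm 1_Q(y)\,dv\quad(x\in\R^{n+1}),\qquad J_j(x)=\int\rho_s(v)\,g(y)\,\tau^2\,dv\quad(x\in G_j).$$
For $\mu$-a.e.\ $x\in G_j$ we have obtained
\begin{equation}\label{divergence}
\Div_SX(x)\geq I_j(x)+\frac{J_j(x)}{2w},\qquad|T_xX(x)|^2\leq2J_j(x).
\end{equation}
The second inequality follows from \eqref{g bound} and the Cauchy--Schwarz inequality.

\smallskip
\emph{Step 3: the upper bound.} We insert $\chi X$ in \eqref{first variation}. By \eqref{bad set} and \eqref{crude}, the complement of $G_j$ contributes $o(1)$ to each term. Hence
\begin{equation}\label{tested}
\int_{G_j}\chi\Big(I_j+\frac{J_j}{2w}\Big)\,d\mu\leq\int_{G_j}\chi\,\nn\cdot X\,d\sigma-\int_{G_j}\nabla\chi\cdot T_xX\,d\mu+o(1).
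\end{equation}
The choice $\chi=1$ shows that $\int_{G_j}J_j\,d\mu\to0$, because $w\to0$. By \eqref{divergence}, the term containing $\nabla\chi$ in \eqref{tested} then tends to zero for every $\chi$.

By (V1), $\nn(x)$ is normal to the tangent plane for $\sigma$-a.e.\ $x$. At such a point, $\nn\cdot\nu>0$ implies $|\nu-\nn|\leq\sqrt2\,\tau$. Given $\eta>0$, we distinguish the cases $\tau\leq\eta$ and $\tau>\eta$ and obtain from \eqref{g bound} that
$$g\,\nn\cdot\nu\leq f(\nn)+C_\eps\eta+\eta^{-2}g\,\tau^2.$$
Integrating in $v$ and recalling that $|X|\leq2$, we find
$$\nn\cdot X\leq f(\nn)+C_\eps\eta+\min\{2,\eta^{-2}J_j\}\qquad\sigma\textrm{-a.e.\ on }G_j.$$
The last summand is bounded and its $\mu$-integral over $G_j$ tends to zero. As $\hh\in L^1(\mu)$, so does its $\sigma$-integral. Moreover $\int_{\R^{n+1}\setminus G_j}I_j\,d\mu\to0$ by \eqref{bad set} and \eqref{crude}. Letting $j\to\infty$ and then $\eta\to0$ in \eqref{tested}, we arrive at
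\begin{equation}\label{upper}
\limsup_{j\to\infty}\int\chi\,I_j\,d\mu\leq\int\chi\,f(\nn)\,d\sigma.
\end{equation}

\smallskip
\emph{Step 4: the lower bound.} For $p\geq0$ let $k_s(p)$ be the integral of $\rho_s$ along a line at distance $p$ from the origin. The function $k_s$ is continuous and nonincreasing, vanishes for $p\geq s$, and satisfies $k_s(p)=s^{-n}k_1(p/s)$ and $\int_{\R^n}k_1(|z|)\,dz=1$. Therefore
$$c_\eps=\int_{\R^n}k_1(|z|+\eps)\,dz$$
is positive and tends to $1$ as $\eps\to0$.

Since the sets $Q_a$ are disjoint, Fubini's theorem gives
\begin{equation}\label{fubini}
\int\chi\,I_j\,d\mu\geq\frac nr\sum_{a\in N_j'}\int_{Q_a}g(y)\int\chi(x)\,\rho_s\big(y-(r-\ell)e-x\big)\,d\mu(x)\,dy.
\end{equation}
In $Q_a$ we keep only the points
$$y=a+(r-\ell+t)u,\qquad u\in U_a\cap D_{\eps,e},\quad|t|<2s.$$
At these points $d(y)=\ell-t$ by Lemma \ref{lem distance}, so $g(y)\geq\exp(-2\eps)$. Also $dy\geq(1-2\eps)^nr^n\,dt\,d\Hm^n(u)$.

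Fix $a$ and $u$, and put $b=a+(r-\ell)(u-e)$. Then $|b-a|\leq\eps^4r=\eps s$ and $y-(r-\ell)e=b+tu$. If $|x-b|<s$, the function $t\mapsto\rho_s(b+tu-x)$ vanishes for $|t|\geq2s$. So for every $x$
$$\int_{-2s}^{2s}\rho_s(b+tu-x)\,dt\geq k_s(|x-b|)\geq k_s(|x-a|+\eps s).$$
The right side is a nonincreasing function of $|x-a|$ that vanishes outside $B_s(a)$. As $a\in G_j$, the layer cake formula and \eqref{lower density} yield
$$\int k_s(|x-a|+\eps s)\,d\mu(x)\geq\kappa_j\,c_\eps.$$
We insert these estimates in \eqref{fubini} and put $q_\eps=\exp(-2\eps)(1-2\eps)^nc_\eps$. By the definition of $m_j$ we obtain
\begin{equation}\label{lower}
\int\chi\,I_j\,d\mu\geq\kappa_j\,q_\eps\int_{N_j'\times D_{\eps,e}}\Big(\inf_{B_s(a)}\chi\Big)\,dm_j(a,u).
\end{equation}
Taking $\chi=1$ in \eqref{upper} and \eqref{lower}, we see that $m_j(N_j'\times D_{\eps,e})$ is bounded. We may therefore replace the infimum by $\chi(a)$ with an error $o(1)$. Finally,
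$$m_j(N_j''\times\Sph^n)\leq n\,\Hm^n(\Sph^n)\,r_j^{n-1}\,\#N_j''\to0.$$
Now \eqref{directional} follows from \eqref{upper} and \eqref{lower}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{comparison}]
For each $\eps$ we cover $\Sph^n$ by at most $C(n)\eps^{-4n}$ caps $D_{\eps,e_i}$. Fix one value of $\eps$ and sum \eqref{directional} over the caps. The choice $\chi=1$ shows that the masses of the $m_j$ are bounded. Choosing functions $\chi$ that vanish on a large ball and equal $1$ outside a larger one, we see that the sequence is tight. So a subsequence converges, against bounded continuous functions, to a finite measure $m$.

The caps are open, so \eqref{directional} holds with $m$ in place of $m_j$. Since $\chi$ is arbitrary, this means that
\begin{equation}\label{limit}
q_\eps\,m(Y\times D_{\eps,e})\leq\int_Yf_{\eps,e}(\nn)\,d\sigma
\end{equation}
for all $\eps$, all $e$ and all Borel sets $Y\subseteq\R^{n+1}$.

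Let $\delta>\eps^4$. If $|u-\nn(x)|>2\delta$ and $u\in D_{\eps,e_i}$, then $|\nn(x)-e_i|>\delta$. Applying \eqref{limit} with $Y=\{|\nn-e_i|>\delta\}$ and summing over $i$, we find
$$q_\eps\,m\big(\{(x,u):|u-\nn(x)|>2\delta\}\big)\leq C(n)\,\eps^{-4n}\exp\Big(2\eps-\frac{\delta^2}{8\eps}\Big)\,\sigma(\R^{n+1}).$$
The right side tends to zero as $\eps\to0$. Since $\delta$ is arbitrary, $m$ is concentrated on the graph of $\nn$.

Now partition a Borel set $Y$ into Borel sets $Y_i$ with $\nn(Y_i)\subseteq D_{\eps,e_i}$. By what we have just proved and by \eqref{limit},
$$m(Y\times\Sph^n)=\sum_im(Y_i\times D_{\eps,e_i})\leq q_\eps^{-1}\exp(2\eps)\,\sigma(Y).$$
Letting $\eps\to0$, we conclude that the first marginal of $m$ equals $\alpha\,\sigma$ for a Borel function $0\leq\alpha\leq1$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{section main}

In this section $n=2$. Theorem \ref{Topping} requires connected envelopes, and we obtain them from the following lemma. Alternatives of this type underlie the diameter bounds of Topping \cite{To08} and of Menne and Scharrer \cite{MS}; we include a proof.

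\begin{lemma}\label{lem alternative}
There is an absolute constant $c>0$ with the following property. If $V$ is an indecomposable integral $2$-varifold in $\R^3$ with integrable mean curvature and $\Sigma=\spt\mu$, then $\Sigma$ is compact and connected, and
\begin{equation}\label{alternative}
\frac{\mu(B_t(x))}{t^2}+\frac{\sigma(B_t(x))}t\geq c\qquad\textrm{for }x\in\Sigma\textrm{ and }0<t<\diam\Sigma.
\end{equation}
\end{lemma}

\begin{proof}
With $\gamma$ from (V3), put $c_1=\min\{1,\frac1{8\gamma}\}$ and $c_2=c_1/(2\gamma)$. Let $s=t/2$, and let $Y$ be the set of $y\in B_s(x)$ with $\Theta^2(\mu,y)\geq1$.

Suppose first that some $y\in Y$ satisfies $\sigma(B_p(y))\leq c_2p$ for all $0<p\leq s$. Let $F(p)=\mu(B_p(y))^{1/2}$. Let $p_0\in(0,s]$ be maximal such that $F(p)\geq c_1p$ on $(0,p_0)$. On this interval (V3) gives $F\leq2\gamma FF'+F/2$, and so $F'\geq2c_1$ almost everywhere. As $F$ is nondecreasing, it follows that $F(p)\geq2c_1p$ on $(0,p_0)$ and $F(p)\geq c_1p$ on $(0,2p_0)$. Thus $p_0=s$, and $\mu(B_t(x))\geq\mu(B_s(y))\geq c_1^2s^2$.

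Otherwise, the Vitali covering lemma gives disjoint balls $B_{p_i}(y_i)\subseteq B_t(x)$ with $\sigma(B_{p_i}(y_i))>c_2p_i$ and $Y\subseteq\bigcup_iB_{5p_i}(y_i)$. We claim that $10\sum_ip_i\geq s$; this gives $\sigma(B_t(x))\geq c_2s/10$. If the claim fails, the set
$$\Gamma=(0,s)\setminus\bigcup_i\big[\,|y_i-x|-5p_i,\ |y_i-x|+5p_i\,\big]$$
has positive length, while $\mu(\{y:|y-x|\in\Gamma\})=0$. Hence the function $p\mapsto\mu(B_p(x))$ has derivative zero at some $p\in\Gamma$. In \eqref{first variation} we multiply $X$ by the cutoff $\min\{1,(p-|y-x|)^+/\delta\}$ and let $\delta\to0$. We obtain
$$\int_{B_p(x)}\Div_SX\,d\mu=\int_{B_p(x)}\hh\cdot X\,d\mu.$$
Since $x\in\Sigma$ and $2p<\diam\Sigma$, the ball $B_p(x)$ splits $V$, a contradiction. This proves \eqref{alternative}.

As $\mu$ and $\sigma$ are finite, \eqref{alternative} implies that $\Sigma$ is bounded. If $\Sigma$ were the union of two disjoint nonempty compact sets, either of them would split $V$.
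\end{proof}

We turn to the proof of the theorem. Put $M=\sigma(\R^3)$ and $A=\mu(\R^3)$. Suppose that \eqref{main inequality} is known for the components $V_i$ in (V4). Then, with the obvious notation,
$$M=\sum_iM_i\geq\sum_i(16\pi A_i)^{1/2}\geq(16\pi A)^{1/2},$$
and the last inequality is strict if there are at least two components. So we may assume that $V$ is indecomposable. Let $\Sigma=\spt\mu$, $K=\conv\Sigma$ and $R=R(K)$, and place the origin so that $K\subseteq\overline{B_R(0)}$.

\smallskip
\emph{Connected envelopes.} Take $G_j$, $r_j$ and $N_j'$ from section \ref{section comparison}. Let $N_j''$ be a maximal subset of $\{x\in\Sigma:\dist(x,G_j)\geq r_j/4\}$ whose points have mutual distances at least $r_j/2$. The balls $B_{r_j/4}(a)$ with $a\in N_j''$ are disjoint and do not meet $G_j$. For large $j$, \eqref{alternative} and \eqref{bad set} give
$$\frac c4\,r_j\,\#N_j''\leq\frac{4\,\mu(\R^3\setminus G_j)}{r_j}+\sigma(\R^3\setminus G_j)\to0.$$
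Thus Theorem \ref{comparison} applies to envelopes $E_j$ of $(N_j'\cup N_j'',r_j)$, and we pass to the subsequence it provides.

Let $O_j$ be the corresponding union of balls. For large $j$ these balls cover $\Sigma$. They are centred on the connected set $\Sigma$, so $O_j$ is connected. By Lemma \ref{lem envelope}, $\partial E_j$ is a closed embedded $C^{1,1}$ surface. We would lower the perimeter by removing a component of $E_j$ that misses $O_j$, or by adding a bounded component of its complement. Hence both $E_j$ and its complement are connected, and so is $\partial E_j$ by the Jordan--Brouwer theorem. Since $\Sigma\subseteq E_j$ and $O_j\subseteq K+B_{r_j}(0)$, Theorem \ref{Topping} and the minimality of $E_j$ give
\begin{equation}\label{envelope bounds}
m_j(\R^3\times\Sph^2)\geq W(K),\qquad\Per(E_j)\leq\Per(K+B_{r_j}(0)).
\end{equation}

\smallskip
\emph{The inequality.} The first variation formula for the position field on $\partial E_j$ and \eqref{measure formula} yield
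$$2\,\Per(E_j)=\int_{\partial E_j}H\,z\cdot\nu_{E_j}\,d\Hm^2(z)=\int(x\cdot u+r_j)\,dm_j(x,u).$$
With $\alpha$ from Theorem \ref{comparison} we define
$$M_*=\int\alpha\,d\sigma,\qquad A_*=\frac12\int\alpha\,x\cdot\nn\,d\sigma.$$
All the measures $m_j$ are supported in the compact set $\Sigma\times\Sph^2$. So we can pass to the limit in \eqref{envelope bounds}, and with \eqref{convex inequalities} we get
\begin{equation}\label{star bounds}
M_*\geq W(K)\geq4\pi R,\qquad A_*\leq A(K).
\end{equation}
On the other hand, \eqref{first variation} with $X(x)=x$ near $\Sigma$ gives $2A=\int x\cdot\nn\,d\sigma$. Since $0\leq\alpha\leq1$, the number $D=M-M_*$ is nonnegative and
$$2(A-A_*)=\int(1-\alpha)\,x\cdot\nn\,d\sigma\leq R\,D.$$
We can now conclude as in \cite[Proposition 2.1]{LW}:
\begin{equation}\label{deficit}
\begin{split}
M^2-16\pi A&\geq M_*^2-16\pi A_*+2(M_*-4\pi R)D+D^2\\
&\geq\big(M_*^2-W(K)^2\big)+\big(W(K)^2-16\pi A(K)\big)+D^2.
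\end{split}
\end{equation}
The three terms in the last line are nonnegative by \eqref{convex inequalities} and \eqref{star bounds}. This proves \eqref{main inequality}.

\smallskip
\emph{The equality case.} A round sphere of multiplicity one gives equality. Conversely, if $M^2=16\pi A$, then the three terms in \eqref{deficit} vanish. As $K$ is not a point, it is a ball of radius $R$. Moreover $M=M_*=W(K)=8\pi R$, and therefore $A=4\pi R^2$.

Every point of $\partial K$ is an extreme point of $\conv\Sigma$, so $\partial K\subseteq\Sigma$. Both $\mu$ and $\sigma$ vanish on the Borel set $\partial K\setminus S$. Hence their $2$-dimensional densities are zero at $\Hm^2$-a.e.\ point of this set; see \cite[Section 3]{Si}. By \eqref{alternative} this cannot happen at any point of $\Sigma$. We conclude that $\Hm^2(\partial K\setminus S)=0$, and thus $\mu\geq\Hm^2\llcorner\partial K$. These two measures have the same total mass, so they are equal. \qed

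\section{Proof of Theorem \ref{main n}}\label{section main n}

We first check that Theorem \ref{AFM} applies to envelopes, which may have singular points when $n\geq7$.

\begin{lemma}\label{lem smoothing}
Every envelope $E$ satisfies
$$m_E(\R^{n+1}\times\Sph^n)\geq n\,\Hm^n(\Sph^n)^{\frac1n}\,\Per(E)^{\frac{n-1}n}.$$
\end{lemma}

\begin{proof}
Let $O$ and $Z$ be as in section \ref{section envelopes}, and fix $\delta>0$. We claim that there is a bounded open set $F\supseteq O$ with $C^{1,1}$ boundary such that
\begin{equation}\label{smoothing}
\int_{\partial F}|H|\,d\Hm^n\leq m_E(\R^{n+1}\times\Sph^n)+C(n)\,\delta.
\end{equation}
If $Z=\varnothing$ we take $F=E$. Otherwise, since $\Hm^{n-1}(Z)=0$, we can cover $Z$ by finitely many balls $B_{t_i}(z_i)$ such that $\sum_it_i^{n-1}<\delta$ and the closures of the doubled balls miss $\overline O$. Let $\zeta$ be the sum of standard smooth cutoff functions that equal $1$ on $B_{t_i}(z_i)$ and are supported in $B_{2t_i}(z_i)$. Comparing $E$ with $E\cup B_t(z)$ gives $\Hm^n(\partial E\cap B_t(z))\leq C(n)t^n$. Hence
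$$\int_{\R^{n+1}}|D^2\zeta|\,dy+\int_{\partial E}|\nabla\zeta|\,d\Hm^n\leq C(n)\,\delta.$$

The mean curvature of a regular level set of $\zeta$ is bounded by $\sqrt n\,|D^2\zeta|/|\nabla\zeta|$. By Sard's theorem and the coarea formula we can choose $t\in(0,1)$ with the following properties. The set $U=\{\zeta>t\}$, which contains $Z$, has smooth boundary. This boundary meets $\partial E$ transversally, in the smooth part of $\partial E$. Moreover
$$\int_{\partial U}|H|\,d\Hm^n+\Hm^{n-1}(\partial U\cap\partial E)\leq C(n)\,\delta.$$
The boundary of $E\cup U$ is of class $C^{1,1}$, except for a corner along the compact smooth manifold $\partial U\cap\partial E$. The normal turns by an angle less than $\pi$ across this corner. Rounding it at a sufficiently small scale therefore adds at most $\pi\Hm^{n-1}(\partial U\cap\partial E)+\delta$ to the integral of $|H|$. This proves the claim.

We write $\partial F$ as a $C^{1,1}$ graph over a smooth hypersurface and mollify. This gives smooth bounded open sets $F_i$ with $|O\setminus F_i|\to0$ and $\int_{\partial F_i}|H|\to\int_{\partial F}|H|$. Applying \eqref{almost minimal} to the sets that contain $F_i$, we find
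$$\Per^*(F_i)\geq\Per(E)-\frac{n+1}r\,|O\setminus F_i|.$$
We apply Theorem \ref{AFM} to $F_i$, let $i\to\infty$, use \eqref{smoothing}, and finally let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main n}]
We use Theorem \ref{comparison} with $N_j''=\varnothing$. For large $j$ the open set $E_j$ contains $G_j$, by \eqref{net}. Up to an $\Hm^n$-null set, $\partial^*(E_j\cup\Omega)$ is contained in $\partial^*E_j\cup(\partial^*\Omega\setminus E_j)$. Therefore
$$\Per^*(\Omega)\leq\Per(E_j\cup\Omega)\leq\Per(E_j)+\mu(\R^{n+1}\setminus G_j).$$
Along the subsequence given by Theorem \ref{comparison}, we deduce from \eqref{bad set} and Lemma \ref{lem smoothing} that
\[
n\,\Hm^n(\Sph^n)^{\frac1n}\,\Per^*(\Omega)^{\frac{n-1}n}\leq\lim_{j\to\infty}m_j(\R^{n+1}\times\Sph^n)=\int\alpha\,d\sigma\leq\int|\hh|\,d\mu.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{volume}]
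The isoperimetric inequality gives
$$\Per^*(\Omega)\geq\Hm^n(\Sph^n)\Big(\frac{|\Omega|}{\omega_{n+1}}\Big)^{\frac n{n+1}},$$
so both inequalities follow from Theorem \ref{main n}. Balls give equality in the volume bound. Conversely, equality in that bound forces equality in the last display. Take $F_i\supseteq\Omega$ of finite volume with $\Per(F_i)\to\Per^*(\Omega)$. The isoperimetric inequality for $F_i$ shows that $|F_i\setminus\Omega|\to0$. By lower semicontinuity, $\Per(\Omega)\leq\Per^*(\Omega)$. Thus $\Omega$ is an isoperimetric set, and so it is a ball up to a null set.
\end{proof}

\end{document}
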